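\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cls}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\Log}{\cls{L}}
\newcommand{\FL}{\cls{FL}}
\newcommand{\NL}{\cls{NL}}
\newcommand{\UL}{\cls{UL}}
\newcommand{\coUL}{\cls{coUL}}
\newcommand{\BPL}{\cls{BPL}}
\newcommand{\FewL}{\cls{FewL}}
\newcommand{\ReachUL}{\cls{ReachUL}}
\newcommand{\ReachFewL}{\cls{ReachFewL}}
\newcommand{\ReachLFew}{\cls{ReachLFew}}
\newcommand{\Dspace}{\cls{Dspace}}
\newcommand{\Uspace}{\cls{Uspace}}
\newcommand{\Amb}{\cls{Nspace}\mbox{-}\cls{Ambiguity}}
\newcommand{\acc}{\mathit{acc}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\head}{\mathrm{head}}
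\newcommand{\Move}{\textnormal{\textsc{Move}}}
\newcommand{\Type}{\textnormal{\textsc{Type}}}
\newcommand{\Step}{\textnormal{\textsc{Step}}}

\title{\bf\LARGE On the Power of Few Paths in Logspace:\\ $\ReachFewL=\Log$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the power of nondeterministic logspace machines that reach each configuration along at most polynomially many paths.
\begin{itemize}
\item[-] We prove that $\ReachFewL=\Log$. The best earlier bounds were $\ReachFewL=\ReachUL\subseteq\UL\cap\coUL$ and deterministic space $O(\log^2 n/\log\log n)$.
\item[-] We show that the accepting paths of such a machine can be counted exactly in deterministic logspace. More generally, $\Amb(s(n),a(n))\subseteq\Dspace(s(n)+\log a(n))$.
\item[-] We deduce that $\Log$ contains all unambiguous linear context-free languages, as well as the few-path connectivity problem that was proposed as a candidate for separating quantum from classical logspace.
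\end{itemize}
\end{abstract}

\section{Introduction}

Does nondeterminism help a logspace machine that has only a few ways of getting anywhere? A nondeterministic machine is \emph{reach-few} if at most polynomially many paths lead from its start configuration to any given configuration, and \emph{reach-unambiguous} if at most one does. The corresponding logspace classes $\ReachFewL$ and $\ReachUL$ go back to Buntrock, Jenner, Lange, and Rossmanith \cite{BJLR91}. The computation tree of such a machine has polynomial size. The obstacle to searching it in logspace is backing up: a configuration may have several predecessors, and we do not know which of them are reachable.

Pavan, Tewari, and Vinodchandran \cite{PTV10} proved that $\ReachFewL\subseteq\UL\cap\coUL$, by combining hashing with the method of Reinhardt and Allender \cite{RA00}. Their theorem has since been strengthened in two directions. Garvin, Stolee, Tewari, and Vinodchandran lowered the upper bound, showing that $\ReachFewL=\ReachUL$ \cite{GSTV14}. Recently Hoza proved that all of $\NL$ equals $\UL$ (see \cite{PV26}, where his technique is described and extended).

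These results leave the deterministic complexity of the class open. Allender and Lange \cite{AL98} showed that $\ReachUL\subseteq\Dspace(\log^2 n/\log\log n)$, which saves a factor $\log\log n$ over Savitch's theorem. To our knowledge this has remained the best bound, and it is also the bound obtained in \cite{Asa26}. The recent equality $\Log=\BPL$ \cite{Ope26} does not apply directly, because even in a tree a random walk may reach a given leaf with exponentially small probability.

\subsection*{Our Results}

\subsubsection*{Deterministic complexity of $\ReachFewL$}

We remove the nondeterminism altogether, at the price of a constant factor in space.

\vspace{2mm}
\noindent{\em Result 1}. $\ReachFewL=\ReachUL=\Log$.
\vspace{2mm}

This implies the bounds on $\ReachFewL$ quoted above. If only the \emph{accepting} paths are required to be few, one gets the class $\FewL$. It lies between $\UL$ and $\NL$, so by Hoza's theorem Result 1 extends to $\FewL$ only if $\Log=\NL$.

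Buntrock, Hemachandra, and Siefkes \cite{BHS93} studied machines that use space $s(n)$ and have at most $a(n)$ paths to each configuration. They simulated these machines in unambiguous space $s(n)\log a(n)$, and \cite{PTV10} improved this to unambiguous space $s(n)+\log a(n)$. We obtain the latter bound deterministically.

\vspace{2mm}
\noindent{\em Result 2}. $\Amb(s(n),a(n))\subseteq\Dspace(s(n)+\log a(n))$.

\subsubsection*{Counting paths}

In \cite{PTV10} the accepting paths of a reach-few machine are counted with the help of an oracle in $\UL\cap\coUL$. We show that no oracle is needed.

\vspace{2mm}
\noindent{\em Result 3}. The number of accepting paths of a reach-few logspace machine is computable in $\FL$. Hence $\ReachLFew=\Log$.

\subsubsection*{Two problems that fall into $\Log$}

Apers and Edenhofer \cite{AE25} gave a quantum logspace algorithm for connectivity in graphs with few paths between every two vertices. They put the problem forward as one that might lie outside classical logspace. Asadulaev \cite{Asa26} placed it in $\ReachUL$. Much earlier, \cite{BJLR91} pointed out that the unambiguous linear context-free languages were not known to be in $\Log$.

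\vspace{2mm}
\noindent{\em Result 4}. Few-path connectivity is in $\Log$. So is every language generated by a linear context-free grammar of polynomial ambiguity.
\vspace{2mm}

Our proof contracts the configuration graph in $O(\log n)$ stages. The operations are pointer jumping and removal of vertices, as in the tree contraction of Miller and Reif \cite{MR85}. As in Reingold's algorithm \cite{Rei08}, the contracted graphs are never stored, and one vertex register is moved along their edges by reversible steps. Three further ideas are shared with the proof of $\Log=\BPL$ \cite{Ope26} and should be credited to it: do not contract through vertices with many incoming edges, measure progress over all vertices at once, and charge the memory of a suspended call to the drop in a recursion parameter. That proof samples from stochastic matrices, whereas we have no probabilities and must preserve every path to the target. The new ingredients are a labelling of the vertices that certifies lower bounds on path counts, and a test for large degree that examines costly edges only after a proportional delay. The proof is self-contained.

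\section{Logspace Classes with Few Paths}

Graphs are directed. A \emph{path} may repeat vertices, and there is an empty path at every vertex. A family of paths is \emph{prefix-free} if no member equals, or is a prefix of, another member. Logarithms are to base 2. For a nondeterministic machine $M$ we write $\acc_M(x)$ for the number of accepting paths on input $x$.

\begin{definition}({\bf Bounded ambiguity})
A nondeterministic machine has \emph{ambiguity} $a(n)$ if, on each input of length $n$, at most $a(n)$ paths lead from the start configuration to any one configuration. It is \emph{reach-few} if it has polynomial ambiguity. $\Amb(s(n),a(n))$ consists of the languages accepted in space $O(s(n))$ with ambiguity $a(n)$.
\end{definition}

\begin{definition}({\bf Reach classes})
\begin{itemize}
\item[-] $\ReachFewL$ consists of the languages accepted by reach-few logspace machines.
\item[-] $\ReachUL$ consists of the languages accepted by logspace machines with ambiguity 1 and at most one accepting path.
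\item[-] $\ReachLFew$ consists of the languages $\{x\mid R(x,\acc_M(x))\}$, where $M$ is a reach-few logspace machine and $R$ is a logspace predicate.
\end{itemize}
\end{definition}

The definitions give $\Log\subseteq\ReachUL\subseteq\ReachFewL\subseteq\ReachLFew$.

\section{$\ReachFewL=\Log$}

All our results follow from one algorithm. We state it here and prove it in Sections~\ref{sec:stages} and~\ref{sec:space}. It makes no assumption about the part of the graph that is not reachable from the start vertex.

\begin{theorem}\label{thm:count}
There is a deterministic algorithm that takes a graph $G$ on $n$ vertices, a vertex $v_0$, a set $F$ of vertices, and an integer $K\ge2$ in binary, and does the following in space $O(\log n+\log K)$.
\begin{enumerate}
\item It decides whether at most $K$ paths start at $v_0$.
\item If so, it outputs the number of these paths that end in $F$.
\end{enumerate}
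\end{theorem}

\begin{theorem}
If $M$ is a reach-few logspace machine, then $\acc_M\in\FL$. Consequently $\ReachLFew=\ReachFewL=\ReachUL=\Log$.
\end{theorem}

\begin{proof}
The configuration graph of $M$ on $x$ is logspace computable. It has polynomially many vertices and polynomially many paths from the start configuration to each. Apply Theorem~\ref{thm:count} with a polynomial $K$, and with $F$ the set of accepting configurations.
\end{proof}

\begin{theorem}
Let $s(n)\ge\log n$, and suppose that $s(n)$ and $\lceil\log a(n)\rceil$ are computable in space $O(s(n)+\log a(n))$. Then $\Amb(s(n),a(n))\subseteq\Dspace(s(n)+\log a(n))$.
\end{theorem}

\begin{proof}
The configuration graph has $2^{O(s(n))}$ vertices, and its edges can be recomputed when needed in space $O(s(n))$. Apply Theorem~\ref{thm:count} with $K=2^{O(s(n))+\lceil\log a(n)\rceil}$.
\end{proof}

\begin{corollary}
The following are in $\Log$.
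\begin{enumerate}
\item The set of tuples $(G,u,v,1^k)$ such that $G$ has at most $k$ paths from any vertex to any vertex, and at least one from $u$ to $v$.
\item The language of any linear context-free grammar in which words of length $n$ have $n^{O(1)}$ derivations.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first part, run the algorithm for every start vertex and every singleton $F$ with $K=nk+1$. Reject if some run finds too many paths, and otherwise inspect the counts.

For the second part, delete the nonterminals that cannot be reached from the start symbol $S$. For an input $w$ of length $n$, write $w[i,j]=w_{i+1}\cdots w_j$. Take a vertex $v_0$, and a vertex $(Y,i,j)$ for each nonterminal $Y$ and $0\le i\le j\le n$. Put an edge from $v_0$ to $(Y,i,j)$ if $Y\to w[i,j]$ is a rule. For $i\le i'\le j'\le j$, put an edge from $(Y',i',j')$ to $(Y,i,j)$ if $Y\to w[i,i']\,Y'\,w[j',j]$ is a rule. The paths from $v_0$ to $(Y,i,j)$ correspond to the derivations of $w[i,j]$ from $Y$. Prefixing a fixed derivation $S\Rightarrow^* xYy$ turns these into distinct derivations of one word of length at most $n+O(1)$, so they are polynomially many. Now count the paths to $(S,0,n)$.
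\end{proof}

\section{Logarithmically many stages are sufficient}\label{sec:stages}

Let $G_0=(V_0,E_0)$ be a graph on $n$ vertices whose indegrees and outdegrees are at most 2. Let $s\ne z$ be vertices such that no edge enters $s$ and no edge leaves $z$. We reduce Theorem~\ref{thm:count} to this case at the end of Section~\ref{sec:space}. Let $N(v)$ be the number of paths of $G_0$ that start at $v$; it may be infinite. We use the constants
\[
A=3^7,\qquad \alpha=A^4,\qquad \lambda=\alpha^5,\qquad B=\alpha^{43},\qquad \beta=B^4 .
\]

We will build multigraphs $G_t=(V_t,E_t)$ for $t=1,2,\ldots$. Stage $t$ selects a set $X_t\subseteq V_t$ of vertices to be removed, and some \emph{chosen} edges along which pointers jump. These selections determine $G_{t+1}$ as follows.

\begin{definition}({\bf The next graph})
A path $e_1\cdots e_k$ of $G_t$ through the vertices $v_0,\ldots,v_k$ is \emph{admissible} if its inner vertices $v_1,\ldots,v_{k-1}$ lie in $X_t$, except that $v_1$ need not when $e_1$ is chosen. An admissible path is \emph{open} if it is empty, or ends in $X_t$, or is a single chosen edge.

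We put $V_{t+1}=V_t\setminus X_t$. Every admissible path of $G_t$ that starts in $V_{t+1}$ and is not open becomes one edge of $G_{t+1}$, with the same two ends. The edges of the path are the \emph{pieces} of the new edge.
\end{definition}

Subpaths of an admissible path are admissible, and its proper prefixes are open. Edges of different stages are regarded as different objects. By passing to pieces repeatedly, every edge or path of $G_t$ \emph{spells} a path of $G_0$.

Each $v\in V_t$ carries two integer labels $\hi_t(v)$ and $\lo_t(v)$, both zero for $t=0$. The \emph{cost} of an edge $e\in E_t$ from $u$ to $v$ is
\[
c(e)=\hi_t(u)-\lo_t(v).
\]
The edge is \emph{free} if its cost is zero. The cost $c(p)$ of a path $p$ is the sum of the costs of its edges.

The cost of an edge is meant to bound, up to a constant factor, the number of bits needed to name the edge at either end. To keep it so, we raise $\hi$ when too many cheap edges leave a vertex, and we lower $\lo$ when too many enter. We cannot afford to count the current edges. Instead we count objects that may spend cost $3i$ only after going $i$ stages into the past.

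\begin{definition}({\bf Probes})
Let $v\in V_t$ and $0\le j\le t$. Consider sequences $(p_1,\ldots,p_j)$ in which $p_i$ is an admissible path of $G_{t-i}$ and
\[
c(p_1)+\cdots+c(p_i)\le 3i\qquad(1\le i\le j).
\]
Such a sequence, whose \emph{depth} is $j$, is
\begin{itemize}
\item[-] a \emph{forward probe} of $v$ if $p_1$ starts at $v$, each $p_{i+1}$ starts where $p_i$ ends, and $p_1,\ldots,p_{j-1}$ are open;
\item[-] a \emph{backward probe} of $v$ if $p_1$ ends at $v$ and each $p_{i+1}$ ends where $p_i$ starts.
\end{itemize}
At stage $t$, the vertex $v$ is \emph{out-crowded} if $v=s$ or if, for some $1\le j\le t$, more than $A^j$ of its forward probes of depth $j$ agree in their first $\lfloor j/2\rfloor$ entries. It is \emph{in-crowded} if $v=z$ or if the same holds for backward probes with $B^j$ in place of $A^j$.
\end{definition}

Crowdedness at stage $t$ depends only on the earlier stages, so we may use it to define stage $t$.

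\begin{definition}({\bf Stage $t$})
A vertex $v\in V_t$ is \emph{balanced} if it is neither out-crowded nor in-crowded and $\hi_t(v)=\lo_t(v)$. Each balanced vertex that has a free edge to a balanced vertex chooses one such edge. The other balanced vertices form $X_t$.

A vertex is \emph{stuck} if it is neither balanced nor out-crowded. A vertex is \emph{held} if it is not in-crowded and a path of one or two free edges of $G_t$ leads to it from a stuck vertex. For $v\in V_{t+1}$ the labels change by
\[
\Delta\hi_t(v)=\begin{cases}2&v\text{ out-crowded},\\ 1&v\text{ balanced},\\ 0&v\text{ stuck},\end{cases}
\qquad
\Delta\lo_t(v)=\begin{cases}-1&v\text{ in-crowded},\\ 0&v\text{ held},\\ 1&\text{otherwise}.\end{cases}
\]
That is, $\hi_{t+1}=\hi_t+\Delta\hi_t$ and $\lo_{t+1}=\lo_t+\Delta\lo_t$.
\end{definition}

The vertices $s$ and $z$ are never balanced, so they are never removed. Everything in this section holds whichever edges are chosen.

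\begin{lemma}\label{lem:basic}
The following hold for every $t$.
\begin{itemize}
\item[(a)] $\lo_t\le\hi_t$, and $0\le c(e)\le3t$ for all $e\in E_t$.
\item[(b)] No edge of $G_t$ with both ends in $X_t$ is free. There are finitely many admissible paths in $G_t$. Each has at most three free edges, and its inner vertices are balanced.
\item[(c)] If $e\in E_{t+1}$ goes from $u$ to $v$ and its pieces form the path $p$, then
\[
c(e)=c(p)+\Delta\hi_t(u)-\Delta\lo_t(v)\ge c(p)-1 .
\]
\item[(d)] The edges of $G_t$ that leave a vertex $u$ spell a prefix-free family of nonempty paths. If $u\neq z$, every path of $G_0$ from $u$ to $z$ has a prefix in this family.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (d) are clear for $t=0$. Assume them for $t$.

A vertex of $X_t$ has no free edge to a balanced vertex. So an edge inside $X_t$ has positive cost, $\hi_t$ decreases along it, and $X_t$ contains no cycle. In an admissible path, every edge other than the first two and the last lies inside $X_t$. Each inner vertex is in $X_t$ or is the head of a chosen edge. This proves (b). Since inner vertices are balanced, $c(p)$ telescopes to $\hi_t(u)-\lo_t(v)$, which proves (c).

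Next we prove (a) for $t+1$. The difference $\hi-\lo$ can decrease only at a stuck vertex that is not in-crowded, and only by one. Such a vertex has $\hi_t>\lo_t$. The upper bound on costs follows from $\hi_{t+1}\le2(t+1)$ and $\lo_{t+1}\ge-(t+1)$. Suppose that $c(e)<0$ in (c). Then all edges of $p$ are free, $u$ is stuck, and $\Delta\lo_t(v)=1$. As $u$ has no chosen edge, all inner vertices of $p$ lie in $X_t$, and so $p$ has at most two edges by (b). But then $v$ is in-crowded or held, a contradiction.

Finally, the edges leaving $u$ in $G_{t+1}$ arise from those leaving $u$ in $G_t$ by finitely many \emph{expansions}. An expansion replaces a nonempty open path by all of its extensions by one edge of $G_t$. The path being replaced ends at a balanced vertex, hence not at $z$. By (d) for that vertex, the expansion preserves both claims of (d).
\end{proof}

By (b), a probe of depth $j$ has at most $6j$ edges. Its \emph{shape} is the list of the lengths of $p_1,\ldots,p_j$. There are at most $\binom{7j}{j}\le2^{7j}$ shapes of depth $j$.

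We now show that the probes suffice to control the degrees. Give an edge or path of cost $c$ the \emph{forward weight} $\alpha^{-c}$ and the \emph{backward weight} $\beta^{-c}$.

\begin{lemma}\label{lem:degree}
For every $t$ and $u\in V_t$, the following hold in $G_t$ with forward weights.
\begin{itemize}
\item[(a)] If $u$ is not out-crowded, then at most $A$ free edges leave $u$, and the other edges leaving $u$ have total weight at most $1/2$.
\item[(b)] If $u$ is not out-crowded, the admissible paths starting at $u$ have total weight at most $\alpha$.
\item[(c)] The edges leaving $u$ have total weight at most $\alpha^2$.
\end{itemize}
The same holds for edges and paths that end at $u$, with backward weights, with ``in-crowded'' for ``out-crowded'', and with $B,\beta$ for $A,\alpha$.
\end{lemma}

\begin{proof}
We use induction on $t$ and treat the forward direction first.

(a) The case $t=0$ is clear, so let $t\ge1$. Let $D(j)$ be the number of forward probes of $u$ of depth $j$. Then $D(0)=1$ and $D(j)\le A^jD(\lfloor j/2\rfloor)$, so $D(1)\le A$ and $D(j)\le A^{2j}$. The pieces of a free edge have total cost at most 1 and thus form a probe of depth 1. Hence at most $A$ free edges leave $u$.

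To an edge $e$ of positive cost leaving $u$ we assign a probe greedily. Put $e^0=e$. Suppose that we have a probe $(p_1,\ldots,p_i)$ whose entries are all open, and an edge $e^i\in E_{t-i}$ that starts where the probe ends, with
\begin{equation}\label{eq:over}
c(p_1)+\cdots+c(p_i)+c(e^i)\ge3i+1 .
\end{equation}
Then $c(e^i)>0$, so $t-i\ge1$ and $e^i$ has pieces. Let $p_{i+1}$ be the longest prefix of its sequence of pieces for which $c(p_1)+\cdots+c(p_{i+1})\le3(i+1)$. If this is the whole sequence, stop and put $j=i+1$. Otherwise write the sequence as $p_{i+1}\,e^{i+1}\,q_{i+1}$, with $e^{i+1}$ a single edge. Then $p_{i+1}$ is open and (\ref{eq:over}) holds for $i+1$, so we can continue.

The edge $e$ is determined by the probe $(p_1,\ldots,p_j)$ and the paths $q_{j-1},\ldots,q_1$. Applying Lemma~\ref{lem:basic}(c) to $e^0,\ldots,e^{j-2}$, and then (\ref{eq:over}) with $i=j-1$, we get
\[
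c(e)\ \ge\ \sum_{i<j}c(p_i)+c(e^{j-1})+\sum_{i<j}c(q_i)-(j-1)\ \ge\ 2j-1+\sum_{i<j}c(q_i).
\]
The starting vertex of $q_i$ is determined by the probe and $q_{j-1},\ldots,q_{i+1}$. The path $q_i$ is admissible in $G_{t-i}$, and it is empty unless that vertex is balanced at stage $t-i$. By (b) for stage $t-i$, the possibilities for $q_i$ have total weight at most $\alpha$. So the edges assigned to one probe of depth $j$ have total weight at most $\alpha^{-(2j-1)}\alpha^{j-1}=\alpha^{-j}$. Summing over probes gives at most $\sum_{j\ge1}(A^2/\alpha)^j\le1/2$.

(b) No edge of such a path has an out-crowded tail. The path consists of at most two edges, then any number of edges inside $X_t$, and then at most one edge. Edges inside $X_t$ are not free. By (a), the total weight is at most $(A+2)^3\sum_{k\ge0}2^{-k}\le\alpha$.

(c) The case $t=0$ is clear. If $u$ is not out-crowded at stage $t-1$, then (b) for that stage and Lemma~\ref{lem:basic}(c) give the bound $\alpha\cdot\alpha$. Suppose that it is out-crowded. Then each edge leaving $u$ in $G_t$ costs at least one more than its sequence of pieces. This sequence is an edge leaving $u$ in $G_{t-1}$, followed by an admissible path that is empty or starts at a balanced vertex. By (c) and (b) for stage $t-1$, the total weight is at most $\alpha^{-1}\cdot\alpha^2\cdot\alpha$.

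For the backward direction, read every path from its end. In (a), take $p_{i+1}$ to be the longest suffix within the cost bound and write the pieces of $e^i$ as $q_{i+1}\,e^{i+1}\,p_{i+1}$. This gives a backward probe, for which openness is not required. In (b), no edge has an in-crowded head. In (c), an edge whose head was in-crowded costs at least one more than its pieces, again by Lemma~\ref{lem:basic}(c). The calculations are unchanged.
\end{proof}

The next lemma says that every increase of $\hi$ is paid for by paths of $G_0$.

\begin{lemma}\label{lem:valid}
For every $t$ and every $u\in V_t\setminus\{s\}$ we have $N(u)\ge(3/2)^{\hi_t(u)}$.
\end{lemma}

\begin{proof}
We count the paths from $u$ while capping the contribution of each single edge. Let $I_t(u)$ be the number of paths of $G_0$ from $u$ that have no prefix spelled by an edge leaving $u$ in $G_t$. For $y>0$ put
\[
f_t(u,y)=I_t(u)+\sum_{e}\min\{y,N(\head(e))\},
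\]
where $e$ ranges over the edges leaving $u$ in $G_t$. By Lemma~\ref{lem:basic}(d), $N(u)=I_t(u)+\sum_eN(\head(e))$. Therefore
\[
\min\{y,N(u)\}\le f_t(u,y)\le N(u).
\]
In passing from $f_t(u,y)$ to $f_{t+1}(u,y)$, each expansion of a path ending at $v$ replaces a term $\min\{y,N(v)\}$ by $f_t(v,y)$. Hence $f_{t+1}(u,y)\ge f_t(u,y)$. If $u$ chooses an edge to $v$, then moreover
\begin{equation}\label{eq:jump}
f_{t+1}(u,y)\ge f_t(u,y)-y+f_t(v,y).
\end{equation}

Let $y_h=\frac12(3/2)^h$. We prove by induction on $t$ that
\[
f_t(u,y_h)\ge2y_h\qquad\text{for } u\in V_t\setminus\{s\}\text{ and } h=\hi_t(u),
\]
which implies the lemma. For $t=0$ the empty path gives $I_0(u)=1=2y_0$. Now let $u\in V_{t+1}\setminus\{s\}$ and $h=\hi_t(u)$. If $u$ is stuck, the claim carries over. If $u$ is balanced, it chooses an edge to a balanced vertex $v$ with $\hi_t(v)=h$. Since $f$ is nondecreasing in $y$, (\ref{eq:jump}) gives $f_{t+1}(u,y_{h+1})\ge3y_h=2y_{h+1}$.

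Suppose that $u$ is out-crowded. For some $j\ge1$ it has more than $A^j/2^{7j}=(3/2)^{7j}$ forward probes of depth $j$ with the same shape. Let $W$ be the family of paths of $G_0$ that they spell. We need three facts about $W$.

First, $W$ is prefix-free. At the first position where two probes of the same shape differ, they have different edges leaving the same vertex of the same graph, and Lemma~\ref{lem:basic}(d) applies.

Second, each $w\in W$ ends at a vertex $x$ with $N(x)\ge(3/2)^{h-5j}$. Along an edge $\hi$ drops by at most the cost of the edge, and on going back one stage it drops by at most 2. So $\hi_{t-j}(x)\ge h-5j$. Also $x\ne s$, because no edge enters $s$. The induction hypothesis for stage $t-j$ gives the bound.

Third, no edge leaving $u$ in $G_t$ spells a proper prefix of a path $w\in W$. We show this by induction on $j$, for all sequences that meet the definition of a forward probe apart from the cost bound. It is trivial for $j=0$. For $j\ge1$, let $w'$ be the path spelled by $(p_2,\ldots,p_j)$, and suppose that an edge with sequence of pieces $p$ spells a proper prefix of $w$. By Lemma~\ref{lem:basic}(d) for $G_{t-1}$, one of $p$ and $p_1$ is a prefix of the other. As $p$ is not open, it is not a proper prefix of $p_1$. If $p=p_1$, then $w'$ is nonempty, so $j\ge2$ and $p_1$ is open, which is also impossible. Thus $p_1$ is a proper prefix of $p$. The next edge of $p$ then spells a proper prefix of $w'$, contrary to the statement for $j-1$ at stage $t-1$.

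Let $w\in W$ end at $x$. By the third fact, $N(x)=I_w+\sum_eN(\head(e))$, where $I_w$ is the number of extensions of $w$ counted in $I_t(u)$ and $e$ ranges over the edges leaving $u$ that spell an extension of $w$. (A path is an extension of itself.) These terms contribute at least $\min\{y,N(x)\}$ to $f_t(u,y)$. By the first fact, different members of $W$ use different terms. Since $y_{h+2}\ge(3/2)^h$, the second fact gives
\[
f_{t+1}(u,y_{h+2})\ge f_t(u,y_{h+2})\ge(3/2)^{7j}(3/2)^{h-5j}\ge2y_{h+2}.\qedhere
\]
\end{proof}

Thus the labels of a vertex with few paths stay small. On the other hand, $\lo$ increases at every vertex that is neither in-crowded nor held. A double count shows that the exceptions are rare in the following weighted sense.

\begin{lemma}\label{lem:potential}
Let $\Phi_t=\sum_{v\in V_t\setminus\{z\}}\lambda^{-\lo_t(v)}$. Then $\Phi_t\le n2^{-t}$ for every $t$.
\end{lemma}

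\begin{proof}
This is clear for $t=0$. Assume it for all stages up to $t$. Let $C$ be the contribution of the in-crowded vertices to $\Phi_t$.

Fix $1\le j\le t$. A backward probe of depth $j$ of a vertex $v\ne z$, read in the order $p_j,\ldots,p_1$, leads from some $x\in V_{t-j}\setminus\{z\}$ to $v$. Along an edge $\lo$ drops by at most the cost of the edge, and on going forward one stage it drops by at most 1. Hence $\lo_t(v)\ge\lo_{t-j}(x)-4j$.

We count these probes from the side of $x$, using \emph{forward} weights. For a fixed $x$ and a fixed shape, their total forward weight is at most $(\alpha^2)^{6j}$ by Lemma~\ref{lem:degree}(c), and each has weight at least $\alpha^{-3j}$. So at most $2^{7j}\alpha^{15j}\le\alpha^{16j}$ of them start at $x$, over all $v$ together. An in-crowded vertex $v\ne z$ has more than $B^j$ backward probes of depth $j$ for some $j$. Therefore
\[
C\le\sum_{j=1}^tB^{-j}\alpha^{16j}\lambda^{4j}\,\Phi_{t-j}\le n2^{-t}\sum_{j\ge1}(2\alpha^{-7})^j\le\alpha^{-6}\,n2^{-t}.
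\]

If $v$ is held because of the stuck vertex $u$, then $u\ne z$ and $\lo_t(v)\ge\hi_t(u)$. By Lemma~\ref{lem:degree}(c), one $u$ accounts for at most $\alpha^2+\alpha^4\le2\alpha^4$ vertices $v$. A stuck vertex is in-crowded or has $\hi_t\ge\lo_t+1$. So the held vertices contribute at most $2\alpha^4(C+\Phi_t/\lambda)$ to $\Phi_t$. The rule for $\Delta\lo_t$ now gives
\[
\Phi_{t+1}\le\lambda C+2\alpha^4\Bigl(C+\frac{\Phi_t}{\lambda}\Bigr)+\frac{\Phi_t}{\lambda}
\le\bigl(3\alpha^{-1}+2\alpha^{-2}+\alpha^{-5}\bigr)\,n2^{-t}\le n2^{-t-1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:end}
If $N(s)\le K_0$ and $T>\log n+2\log\lambda\cdot\log K_0$, then every edge leaving $s$ in $G_T$ ends at $z$. Whenever all edges leaving $s$ in $G_T$ end at $z$, their number is the number of paths from $s$ to $z$ in $G_0$.
\end{proposition}

\begin{proof}
Suppose that an edge leads from $s$ to $v\ne z$. Then $v\ne s$ and $N(v)\le N(s)\le K_0$. By Lemma~\ref{lem:valid}, $\lo_T(v)\le\hi_T(v)\le2\log K_0$. Hence $\Phi_T\ge\lambda^{-2\log K_0}>n2^{-T}$, contrary to Lemma~\ref{lem:potential}. The second statement follows from Lemma~\ref{lem:basic}(d), since no edge leaves $z$.
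\end{proof}

\section{Complexity of the Contracted Graphs}\label{sec:space}

It remains to follow the edges of $G_T$ in space $O(T+\log n)$. We keep a single vertex in a global register, the \emph{cursor}. A suspended procedure remembers how to get back to its vertex, but not the name of that vertex.

For each $t$, $c$, and $v\in V_t$, we will number the edges of cost $c$ leaving $v$ in $G_t$ as $1,2,\ldots$, and likewise those entering $v$. The two numbers of an edge are its \emph{out-port} and its \emph{in-port}. By Lemma~\ref{lem:degree}(c) they are at most $\beta^{c+2}$. So they have $O(c+1)$ bits, with a constant that does not depend on $t$. In $G_0$ we order the edges at a vertex by their other ends. For $t\ge1$ we order them by short descriptions, which we now define.

\begin{definition}({\bf Parse tree})
The \emph{parse tree} of an edge $e\in E_t$, $t\ge1$, is an ordered tree whose nodes at depth $i$ are edges of $G_{t-i}$. The root is $e$. A node at depth $i\ge1$ is a leaf if its cost is at most $3i$. The children of any other node, the root included, are its pieces.
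\end{definition}

The edges of $G_0$ are free, so the tree is well defined and has depth at most $t$.

\begin{lemma}\label{lem:parse}
The parse tree of an edge of cost $c$ has $O(c+1)$ nodes, and its leaves have total cost $O(c+1)$.
\end{lemma}

\begin{proof}
Let $k$ be the number of internal nodes. Replacing a node by its children raises the total cost by at most one, by Lemma~\ref{lem:basic}(c). Since costs are nonnegative, any set of nodes of which none is an ancestor of another has total cost at most $c+k$.

Consider the internal nodes, other than the root, whose children are all leaves. Each of the $k-1$ internal nodes below the root is one of these or an ancestor of one. So their depths add up to at least $k-1$. Each costs more than three times its depth. Hence $3(k-1)\le c+k$, that is, $k\le(c+3)/2$. The leaves have total cost at most $c+k$, so at most $c+k$ of them are not free. At most $3k$ are free, by Lemma~\ref{lem:basic}(b).
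\end{proof}

The \emph{out-code} of an edge lists the unlabelled ordered parse tree and, for each leaf, its cost in unary and its out-port. The \emph{in-code} uses in-ports instead. By Lemma~\ref{lem:parse}, with a fixed binary encoding both codes have at most $\gamma(c+1)$ bits for an absolute constant $\gamma$. An edge of $G_t$ is determined by its tail and its out-code, and also by its head and its in-code.

We assign out-ports in the lexicographic order of out-codes, and in-ports in that of in-codes. At stage $t$, a vertex that chooses an edge takes the eligible one with the least out-port. The codes in $G_t$ mention only ports of earlier graphs, so these definitions are not circular.

We use three mutually recursive procedures. Each is called with the cursor at a vertex $v\in V_t$, and each has a \emph{level}.
\begin{itemize}
\item[-] $\Move(t,c)$, of level $6t+c$, receives a direction and a port. If an edge of $G_t$ of cost $c$ leaves (or enters) $v$ at this port, it moves the cursor to the other end and returns the port of the edge there. Otherwise it reports failure and leaves the cursor at $v$.
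\item[-] $\Type(t)$, of level $6t$, reports whether $v$ is out-crowded, whether it is in-crowded, and whether $\hi_t(v)=\lo_t(v)$.
\item[-] $\Step(t)$, of level $6t+1$, reports whether $v\in X_t$. If $v\notin X_t$, it also reports $\Delta\hi_t(v)$, $\Delta\lo_t(v)$, and the out-port of the edge chosen by $v$, if there is one.
\end{itemize}
The last two return $O(1)$ bits and restore the cursor. A successful $\Move$ is undone by calling it in the opposite direction with the returned port.

\begin{lemma}\label{lem:space}
A call of level $\ell$ can be carried out in space $O(\ell+\log n)$.
\end{lemma}

\begin{proof}
We implement the procedures so that they obey the following rule, with an absolute constant.
\begin{quote}
A procedure of level $\ell$ calls only procedures of levels $\ell'<\ell$, and it retains $O(\ell-\ell')$ bits while such a call is running.
\end{quote}
The retained bits then add up to $O(\ell)$ along any chain of calls. Between calls, the running procedure may use a shared scratch area of $O(\ell+\log n)$ bits. The stage number is kept in a global register. A caller that lowers it by $i$ remembers $i$ and restores it afterwards.

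\medskip\noindent{\em Implementing $\Step(t)$.} The answer is determined by the values of $\Type(t)$ at $v$, at the heads of the free edges leaving $v$, and at the vertices from which one or two free edges lead to $v$. Free edges have ports of constant size. So we visit these vertices with $\Move(t,0)$ while retaining $O(1)$ bits. All calls have level $6t$.

\medskip\noindent{\em Implementing $\Move(t,c)$.} For $t=0$ we consult $G_0$ directly. Let $t\ge1$. We first explain how to test whether a string of at most $\gamma(c+1)$ bits is the out-code of an edge of cost $c$ leaving the cursor.

Check that the string is well formed, that its tree has depth between 1 and $t$, and that each leaf at depth $i$ has a stated cost $c'\le3i$. Then process the tree recursively from left to right. At a leaf of depth $i$, call $\Move(t-i,c')$ and keep the returned port. At an internal node of depth $i$, process the children in order, and call $\Step(t-i-1)$ before the first child and after each child. Keep the answers. They tell us whether the children form an admissible path that starts outside $X_{t-i-1}$ and is not open, that is, whether the node is an edge of $G_{t-i}$. They also give its cost, by Lemma~\ref{lem:basic}(c). Check that this cost exceeds $3i$ if $i\ge1$, and equals $c$ at the root. Costs of internal nodes are recomputed in the scratch area and are not retained.

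We stop at the first failure. Hence the cursor is in $V_{t-i}$ whenever we begin or complete a node of depth $i$, and every call is legal. The kept ports allow us to return to the starting vertex at any time. If all checks succeed, we have traversed the edge and these ports give its in-code. In-codes are tested in the same way, from right to left.

To move forward through port $m$, test the strings in lexicographic order until the $m$th valid out-code appears, and traverse that edge. Report failure if there is none. At the head, count the valid in-codes up to that of the traversed edge, and return the count. Moving backward is symmetric. We retain a constant number of strings and counters of length $O(c+1)$, the ports of the leaves, and $O(1)$ bits for each node. This is $O(c+1)$ bits in all. Every call has level at most $6t-3$, which is at least $c+3$ below the level of $\Move(t,c)$. So the rule is obeyed.

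\medskip\noindent{\em Implementing $\Type(t)$.} For $i\ge1$, say that a call has \emph{lag} $i$ if it is to $\Step(t-i)$ or to $\Move(t-i,c')$ with $c'\le3i$. Its level is at most $6t-3i$. It suffices to make only such calls, and to retain $O(i)$ bits during a call of lag $i$.

To compare the labels, we evaluate
\[
\hi_t(v)-\lo_t(v)=\sum_{i=1}^t\bigl(\Delta\hi_{t-i}(v)-\Delta\lo_{t-i}(v)\bigr)
\]
in the order $i=1,2,\ldots,t$. During the call of lag $i$ the partial sum has absolute value at most $3i$.

To test whether $v\ne s$ is out-crowded, arrange its forward probes in a tree. The parent of a probe is obtained by deleting the last edge of its last entry, or by deleting that entry if it is empty. We search this tree depth first, with the cursor at the end of the current probe. We record the shape of this probe, the cost (in unary) and both ports of each of its edges, and the answers of $\Step(t-i')$ at the vertices of each entry $p_{i'}$. A probe of depth $i$ has at most $6i$ edges and cost at most $3i$, so the record has $O(i+1)$ bits. It shows whether the entries are admissible and whether they are open.

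The children of a probe are tried in a fixed order: first the edges within the cost bound, by cost and port, and then a new empty entry. The record therefore also determines where the search continues, and no other history is needed. Testing a candidate of depth $i$, or moving between it and its parent, needs only calls of lag $i$.

At each probe of depth $i$, and for each $j\in\{2i,2i+1\}$ with $1\le j\le t$, we suspend this search and run a second one. The second search visits the probes of depths $i+1,\ldots,j$ whose first $i$ entries are the current probe. It counts those of depth $j$, with a counter that stops at $A^j+1$. This counter has $O(i+1)$ bits, and it exists only during calls of lag greater than $i$. So the rule is obeyed, and $v$ is out-crowded exactly when one of these counters exceeds $A^j$.

The test for being in-crowded is the same, except that edges are added at the beginning of the last entry, openness is not checked, and $B$ replaces $A$.

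All loops are finite and levels decrease along calls, so every call terminates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Add to $G$ a vertex $s'$ with an edge to $v_0$, and a vertex $z'$ with an edge from each vertex of $F$. Number the vertices $1,\ldots,m$, where $m=n+2$. Replace each vertex $v$ by a directed path $v^1\to v^2\to\cdots\to v^{2m}$, and each edge $(u,v)$ by an edge from $u^{m+v}$ to $v^{u}$. Call the result $G_0$, and put $s=(s')^1$ and $z=(z')^{2m}$.

The graph $G_0$ has $2m^2$ vertices and meets the assumptions of Section~\ref{sec:stages}. Its edges can be recomputed in space $O(\log n)$. Its paths from $s$ to $z$ correspond one to one to the paths of $G$ from $v_0$ to $F$. If at most $K$ paths of $G$ start at $v_0$, then at most $2K+1$ paths start at $s'$, and so $N(s)\le K_0:=2m(2K+1)$.

Take an integer $T>\log(2m^2)+2\log\lambda\cdot\log K_0$ with $T=O(\log n+\log K)$. Place the cursor at $s$. For each $c\le3T$, use $\Move(T,c)$ to follow the edges at out-ports $1,2,\ldots$ until it fails, returning to $s$ each time. By Lemma~\ref{lem:basic}(a) this visits every edge leaving $s$ in $G_T$. The levels are at most $9T$ and the counters have $O(T)$ bits, so by Lemma~\ref{lem:space} the space is $O(\log n+\log K)$ on every input.

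Now apply Proposition~\ref{prop:end}. If some edge ends at a vertex other than $z$, then more than $K$ paths start at $v_0$. Otherwise the number of edges is exactly the number of paths from $v_0$ to $F$. One run with all vertices of $G$ in place of $F$ therefore decides whether at most $K$ paths start at $v_0$. If so, a second run gives the required count.
\end{proof}

\end{document}
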